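\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Prob}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\1}{\mathbf 1}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Winf}{\mathcal W_\infty}

\begin{document}

\title[Charge fluctuations on complex manifolds]{Charge fluctuations and optimal matching for $\beta$-ensembles on complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60G55; 32L05; 32A25; 82B05}
\keywords{$\beta$-ensemble; local law; Jancovici--Lebowitz--Manificat law; concentration operator; optimal matching}

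\begin{abstract}
Consider $N$ random points on a compact K\"ahler manifold of dimension $n$, with density proportional to the power $2\beta$ of the Slater determinant of a positive line bundle. For $n=1$ this is essentially a Coulomb gas, while for $n\ge2$ the energy is not a sum of pair interactions. We prove a local law down to the microscopic scale, in every dimension and at every temperature. In microscopic units, the probability that a ball of radius $R$ has an excess, or a deficit, of $wR^{2n-1}$ points is $\exp(-\Theta(\beta w^3R^{2n-1}))$ whenever $\max(1,\beta^{-1/2})\lesssim w\lesssim R$. This is the middle regime of the Jancovici--Lebowitz--Manificat law, extended to all dimensions. For fixed $\beta$ it follows that, with high probability, the points can be matched with any Fekete configuration by moving each of them a distance $O((\log N)^{1/(2n+2)})$.
\end{abstract}

\maketitle

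The subject of this paper is the small scale distribution of Berman's $\beta$-ensembles. We show that the number of particles in an arbitrary set agrees with its Bergman measure, up to the volume of a thin layer around the boundary, and for balls we find the order of the cost of a larger error. The proof applies Landau's eigenvalue count to a concentration operator in a tilted Hermitian metric. The count shows that a configuration with a deficit can be improved by exchanging many particles at once.

\section{$\beta$-ensembles}

\subsection{Line bundles and Bergman measures}
Let $(X,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n$, and let $k$ be a large parameter. We work in \emph{microscopic units}: the distance $d$, the balls $B(a,r)$, the volume $dV$ and all norms of derivatives refer to the metric $k\omega$. Thus $X$ has diameter of order $\sqrt k$.

Let $F$ be a holomorphic line bundle on $X$ with a smooth Hermitian metric $|\cdot|$. If a local holomorphic frame has squared length $e^{-\Phi}$, the curvature form is $i\partial\dbar\Phi$. For $\Lambda\ge1$, we call the metric \emph{$\Lambda$-admissible} if
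\begin{equation}\label{adm}
\Lambda^{-1}k\omega\le i\partial\dbar\Phi\le\Lambda k\omega .
\end{equation}
We assume \eqref{adm} throughout, and also that $k\ge k_0$. The number $k_0$ and all constants $c,C,c_0,C_0,\ldots$ are positive and depend only on $(X,\omega)$ and $\Lambda$. In particular they do not depend on the temperature.

Let $H=H^0(X,F)$ with the $L^2(dV)$ norm, and let $e_1,\ldots,e_N$ be an orthonormal basis. We write $K(x,y)$ for the reproducing kernel, $\rho=\sum|e_j|^2$ for its value on the diagonal, and
$$d\sigma=\rho\,dV$$
for the \emph{Bergman measure}. Its mass is $N\asymp k^n$.

The main example is $F=L^k$, where $L$ has curvature $\omega$. In that case $\rho=(2\pi)^{-n}+O(1/k)$, see \cite{Z}.

\subsection{The local law}
For $x\in X^N$ put $D(x)=\det(e_i(x_j))$. The \emph{$\beta$-ensemble} at inverse temperature $\beta>0$ is the probability measure
$$d\Prob(x)=Z^{-1}|D(x)|^{2\beta}\,dV(x_1)\cdots dV(x_N).$$
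It is determinantal when $\beta=1$. The maximizers of $|D|$ are the \emph{Fekete configurations}. We let
$$\mu=\delta_{x_1}+\cdots+\delta_{x_N},\qquad w_\beta=\max(1,\beta^{-1/2}).$$
The value of $\beta$ may depend on $k$ in any way.

\begin{thm}\label{main}
Let $\Omega$ be a Borel set, different from $\emptyset$ and $X$. Suppose that $C_0w_\beta\le w\le c_0\sqrt k$, and put
$$W=V\bigl(\{x:\dist(x,\partial\Omega)<w\}\bigr).$$
Then
$$\Prob\bigl(|\mu(\Omega)-\sigma(\Omega)|\ge CW\bigr)\le\exp(-c\beta w^2W).$$
\end{thm}

The proof is in \S\ref{three}. No regularity of $\Omega$ is assumed, and the estimate contains no factor depending on $N$.

\subsection{The case of balls}
For balls the bound is sharp, up to the constant in the exponent.

\begin{thm}\label{jlm}
Let $B=B(a,R)$, where $R\le c\sqrt k$, and suppose that $Cw_\beta\le w\le cR$. For each choice of sign,
$$e^{-C\beta w^3R^{2n-1}}\le\Prob\bigl(\pm(\mu(B)-\sigma(B))\ge wR^{2n-1}\bigr)\le e^{-c\beta w^3R^{2n-1}}.$$
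\end{thm}

This is proved in Section \ref{balls}. For fixed $\beta$ and $2n-1<\alpha<2n$, a discrepancy $R^\alpha$ therefore has probability $\exp(-\Theta(R^{3\alpha-4n+2}))$. In the main example one may replace $\sigma(B)$ by $(2\pi)^{-n}V(B)$, since the difference is $O(R^{2n}/k)$.

\subsection{Optimal matching}
Let $\Winf(\mu,\sigma)$ be the least $r$ for which $\mu$ and $\sigma$ have a coupling supported in $\{d(x,y)\le r\}$. Put
$$w_*=\max\left\{w_\beta,\ \Bigl(\frac{\log N}{\beta}\Bigr)^{1/(2n+2)}\right\}.$$

\begin{thm}\label{match}
If $Cw_*\le w\le c\sqrt k$, then
$$e^{-C\beta w^{2n+2}}\le\Prob\bigl(\Winf(\mu,\sigma)>w\bigr)\le e^{-c\beta w^{2n+2}}.$$
\end{thm}

\begin{cor}\label{fek}
Let $(z_1,\ldots,z_N)$ be a Fekete configuration. Then $\Winf(\sum\delta_{z_j},\sigma)\le C$. Moreover, with $\Prob$-probability at least $1-1/N$ there is a permutation $\pi$ such that $d(x_j,z_{\pi(j)})\le Cw_*$ for every $j$.
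\end{cor}

Both statements are proved in Section \ref{matching}. Note that $w_*$ is bounded when $\beta\gtrsim\log N$.

\begin{rem}
Discrepancies smaller than the perimeter $R^{2n-1}$ are not treated here. Nor do we treat metrics whose curvature changes sign.
\end{rem}

\subsection{Earlier work and related topics}
Jancovici, Lebowitz and Manificat \cite{JLM} predicted that for the planar Coulomb gas a discrepancy $R^\alpha$ in a disk, with $1<\alpha<2$, costs $R^{3\alpha-2}$. For the determinantal case see Fenzl and Lambert \cite{FL}. At general temperature, mesoscopic local laws for the planar gas are due to Lebl\'e \cite{Le} and to Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY}. Armstrong and Serfaty \cite{AS} reached the scale $w_\beta$, and Thoma \cite{T} obtained overcrowding bounds. These works rely on the Coulomb pair interaction, which is absent when $n\ge2$.

In arbitrary dimension, Berman \cite{B} proved a large deviation principle at the macroscopic scale, and Dinh and Nguy\^en \cite{DN} gave quantitative estimates. Carroll, Marzo, Massaneda and Ortega-Cerd\`a \cite{CMMO} found the order of the expected $1$-Wasserstein distance when $2\beta\ge1$. That distance is an average over all particles, and does not control a given microscopic ball. Fekete configurations equidistribute by Berman, Boucksom and Witt Nystr\"om \cite{BBW}, and their discrepancy in balls was estimated by Lev and Ortega-Cerd\`a \cite{LO}. We know of no earlier microscopic local law for $n\ge2$ and general finite $\beta$.

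Several ingredients of our proof are borrowed. Counting the eigenvalues of a concentration operator by means of two traces is Landau's method \cite{L}. Its combination with Lagrange interpolation was developed for Fekete points by Marzo and Ortega-Cerd\`a \cite{MO}, by Ameur and Ortega-Cerd\`a \cite{AO}, and in \cite{LO}. Ameur and Romero \cite{AR} carried it to the planar gas with $\beta\gtrsim\log N$. The change of variables in \S\ref{swap} appears, for a single particle, in \cite{A} and \cite{CMMO}. What allows us to reach all temperatures, with the sharp exponent, is to tilt the metric and to exchange about $W$ particles simultaneously. The comparison of a crowded ball with a larger one in Section \ref{crowd} is in the spirit of \cite{T}. The passage from discrepancy to matching follows Laczkovich \cite{La}.

\section{Concentrated sections and exchanges of particles}

\subsection{A smooth signed distance}
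From here to the end of Section \ref{crowd}, we fix $\Omega$, $w$ and $W$ as in Theorem \ref{main}, with $C_0$ sufficiently large and $c_0$ sufficiently small. In particular $W\ge cw^{2n}\ge1$.

Let $d_\Omega$ be the signed distance to $\partial\Omega$, nonpositive on $\Omega$. Take a smooth partition of unity $\{\varphi_a\}$, subordinate to balls $B(a,w/2)$ with bounded overlap, such that $|\nabla^j\varphi_a|\le Cw^{-j}$ for $j=1,2$. Define
$$t=2+w^{-1}\sum_a d_\Omega(a)\varphi_a,\qquad g=e^{-|t|}.$$
Since $d_\Omega$ is $1$-Lipschitz,
\begin{equation}\label{t}
|t-2-d_\Omega/w|\le1,\qquad|\nabla t|\le C/w,\qquad|\nabla^2t|\le C/w^2.
\end{equation}
In particular $t\ge1$ outside $\Omega$.

A maximal $2w$-separated subset of $\partial\Omega$ has at most $CWw^{-2n}$ points. It follows that $V(\{|d_\Omega|<jw\})\le Cj^{2n}W$ for $j\ge1$, and hence
\begin{equation}\label{g}
\int_Xg\,dV\le CW.
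\end{equation}

Put $h=\varepsilon w^2$, where the constant $\varepsilon>0$ is so small that the \emph{tilted metrics} $|\cdot|^2e^{st}$, $0\le s\le h$, are $2\Lambda$-admissible. This is possible by \eqref{t}. Finally, let
$$Y=\{t\le-1\}.$$

\subsection{Three lemmas}\label{three}
The first lemma provides many sections which, in the tilted metric, are concentrated well inside $\Omega$.

\begin{lem}\label{landau}
There is a subspace $A\subset H$ with $\dim A\ge\sigma(\Omega)-CW$ such that
$$\int_Y|f|^2e^{ht}\,dV\ge\frac12\int_X|f|^2e^{ht}\,dV,\qquad f\in A.$$
\end{lem}

See Section \ref{spectrum} for the proof. The second lemma is a rough bound for the number of particles near $\partial\Omega$.

\begin{lem}\label{rough}
There is a constant $C_1$ such that $\Prob\bigl(\sum_jg(x_j)>C_1W\bigr)\le e^{-\beta w^2W}$.
\end{lem}

This is proved in Section \ref{crowd}. The third lemma, proved in Section \ref{exchange}, says that $\Omega$ rarely contains far fewer than $\dim A$ particles.

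\begin{lem}\label{deficit}
Let $p=\lceil W\rceil$, and let $\mathcal E$ be the event that $\mu(\Omega)\le\dim A-p$ and $\sum_jg(x_j)\le C_1W$. Then $\Prob(\mathcal E)\le e^{-\beta hp/4}$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}]
The three lemmas give
$$\Prob\bigl(\mu(\Omega)\le\sigma(\Omega)-CW\bigr)\le e^{-\beta w^2W}+e^{-\varepsilon\beta w^2W/4}.$$
Since $\mu(X)=\sigma(X)=N$, an excess in $\Omega$ is a deficit in $X\setminus\Omega$, which has the same boundary. The same bound therefore holds for the excess. Finally, $\beta w^2W\ge C_0^2$ is large, so the sum of the four terms is at most $e^{-c\beta w^2W}$.
\end{proof}

\subsection{Auxiliary lemmas}
Let $P$ be the orthogonal projection of $L^2(X,F)$ onto $H$. The next estimates are standard. We need them uniformly over all admissible metrics, so a proof is included in the appendix.

\begin{lem}\label{std}
\begin{enumerate}
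\item[(i)] For $1\le r\le c\sqrt k$, the ball $B(a,r)$ has $2$-bi-Lipschitz holomorphic coordinates $z$ with $z(a)=0$, and a holomorphic frame of $F$ for which $|\Phi|\le Cr^2$ and $|\nabla\Phi|\le Cr$.
\item[(ii)] If $\theta$ is a smooth real function with $|\nabla\theta|+|\nabla^2\theta|\le c$, then every smooth section $f$ satisfies
$$\int|f-Pf|^2e^\theta\,dV\le C\int|\dbar f|^2e^\theta\,dV.$$
\item[(iii)] We have $c\le\rho\le C$. Moreover, $|K(x,y)|\ge c$ when $d(x,y)\le c$.
\end{enumerate}
\end{lem}

For bounded real functions $u,v$ define
\begin{equation}\label{cov}
\begin{split}
\Cov(u,v)&=\int uv\,d\sigma-\iint u(x)v(y)|K(x,y)|^2\,dV(x)\,dV(y)\\
&=\frac12\iint(u(x)-u(y))(v(x)-v(y))|K(x,y)|^2\,dV(x)\,dV(y)\\
&=\sum_j\bigl\langle(I-P)(ue_j),(I-P)(ve_j)\bigr\rangle .
\end{split}
\end{equation}
The three expressions agree by the reproducing property.

\begin{lem}\label{covlem}
\begin{enumerate}
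\item[(i)] For smooth $u,v$, and $\theta$ as in Lemma \ref{std}(ii),
$$|\Cov(u,v)|^2\le C\int|\nabla u|^2e^\theta\,dV\int|\nabla v|^2e^{-\theta}\,dV.$$
\item[(ii)] Let $v$ be smooth, and let $\sigma_s$ and $\Cov_s$ correspond to the metric $|\cdot|^2e^{sv}$. For bounded $u$,
$$\frac d{ds}\int u\,d\sigma_s=\Cov_s(u,v).$$
\end{enumerate}
\end{lem}

\begin{proof}
For (i), apply the Cauchy--Schwarz inequality, with weights $e^{\pm\theta}$, to the last line of \eqref{cov}. Then use Lemma \ref{std}(ii), the identity $\dbar(ue_j)=e_j\,\dbar u$, and $\rho\le C$.

For (ii), let $M_s[u]$ be the Gram matrix of a fixed basis of $H$ with respect to the weight $ue^{sv}$, and let $M_s=M_s[1]$. Then $\int u\,d\sigma_s=\tr(M_s^{-1}M_s[u])$. Its derivative is
$$\tr(M_s^{-1}M_s[uv])-\tr(M_s^{-1}M_s[v]M_s^{-1}M_s[u]),$$
which is the first line of \eqref{cov}.
\end{proof}

\subsection{Notation}
We write $\mu(u)$ and $\sigma(u)$ for the integrals of a function $u$. For a tuple $y=(y_1,\ldots,y_p)$ we abbreviate $u(y)=u(y_1)\cdots u(y_p)$ and $dy=dV(y_1)\cdots dV(y_p)$. If $S\subset\{1,\ldots,N\}$, then $x_S=(x_j)_{j\in S}$. Unnumbered constants may change from line to line.

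By \emph{cells of size $r$} we mean the Voronoi cells $Q_a$ of a maximal $r$-separated set $\{a\}\subset X$, with ties broken so that they form a partition. Thus $B(a,r/2)\subset Q_a\subset B(a,r)$.

\section{The concentration operator in the tilted metric}\label{spectrum}

In this section we prove Lemma \ref{landau}. A subscript $s$ refers to the metric $|\cdot|^2e^{st}$.

Let $\chi=\chi_0(t)$, where $\chi_0$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. The concentration operator
$$Tf=P_h(\chi f),\qquad f\in H,$$
is self-adjoint for the tilted inner product, and $0\le T\le I$.

\subsection{Trace estimates}
By \eqref{t}, the functions $\chi-\1_\Omega$, $\chi(1-\chi)$ and $\nabla\chi$ vanish outside $\{|t|\le3\}$. By \eqref{g}, this set has volume at most $CW$. In particular $|\sigma(\chi)-\sigma(\Omega)|\le CW$.

Since $w$ is large, we may take $\theta=\sqrt{1+t^2}$ in Lemma \ref{covlem}(i). For $0\le s\le h$ this gives
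$$|\Cov_s(\chi,t)|^2\le C\cdot\frac W{w^2}\cdot\frac1{w^2}\int g\,dV\le\frac{CW^2}{w^4}.$$
Integrating Lemma \ref{covlem}(ii) over $0\le s\le h=\varepsilon w^2$, we obtain
\begin{equation}\label{tr1}
\tr T=\sigma_h(\chi)\ge\sigma(\Omega)-CW.
\end{equation}
Also, by \eqref{cov} and Lemma \ref{covlem}(i) with $\theta=0$,
\begin{equation}\label{tr2}
\tr T-\tr T^2=\sigma_h\bigl(\chi(1-\chi)\bigr)+\Cov_h(\chi,\chi)\le CW.
\end{equation}

\subsection{Proof of Lemma \ref{landau}}
Let $A$ be spanned by the eigenvectors of $T$ with eigenvalue at least $1/2$. For $0\le\lambda\le1$ we have $\1_{\{\lambda\ge1/2\}}\ge\lambda-2\lambda(1-\lambda)$. Hence \eqref{tr1} and \eqref{tr2} give $\dim A\ge\sigma(\Omega)-CW$. Since $\chi\le\1_Y$, every $f\in A$ satisfies
$$\int_Y|f|^2e^{ht}\,dV\ge\langle Tf,f\rangle_h\ge\tfrac12\|f\|_h^2.$$
This proves the lemma. \qed

\section{Exchanging many particles}\label{exchange}

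In this section we prove Lemma \ref{deficit}. The letter $S$ ranges over the $p$-element subsets of $\{1,\ldots,N\}$. For $y\in X^p$, let $x^{S,y}$ be the configuration obtained from $x$ by replacing $x_S$ with $y$. When $D(x)\ne0$, which holds almost everywhere, put
$$\Delta_S(x,y)=\frac{|D(x^{S,y})|}{|D(x)|}.$$
We also set
$$q=e^{-h|t|/2}\,\1_{\{|t|\ge1\}}.$$
If $C_0$ is large, then $h\ge4$ and $\beta h\ge4$, and consequently
\begin{equation}\label{q}
q\le g\sqrt q,\qquad q^\beta\le e^{-\beta h/4}g.
\end{equation}
We shall repeatedly use that $W^p\le p^p\le e^pp!$.

\subsection{A deficit makes some exchange profitable}

\begin{lem}\label{gain}
If $x\in\mathcal E$ and $D(x)\ne0$, then
$$\sum_S\int_{X^p}q(x_S)^\beta q(y)^\beta\Delta_S(x,y)^{2\beta}\,dy\ge C^{-(1+\beta)p}\,p!.$$
\end{lem}

\begin{proof}
Since $\mu(\Omega)\le\dim A-p$, there are sections $f_1,\ldots,f_p\in A$, orthonormal in the tilted norm, which vanish at every $x_j\in\Omega$. Define
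$$G(y)=|\det(f_i(y_l))|\prod_{l=1}^pe^{ht(y_l)/2},\qquad y\in X^p.$$
We have $\sum_i|f_i|^2e^{ht}\le\rho_h\le C$, so Hadamard's inequality bounds $G$ from above. The integral of $G^2$ over $Y^p$ is $p!$ times the determinant of the tilted Gram matrix of the $f_i$ over $Y$. That matrix is at least $I/2$ by Lemma \ref{landau}. Thus
\begin{equation}\label{G}
G\le C^p,\qquad\int_{Y^p}G^2\,dy\ge2^{-p}p!.
\end{equation}

Identify the fibre of $F$ at each $x_j$ isometrically with $\C$. Let $\ell_j\in H$ be the Lagrange sections, determined by $\ell_j(x_i)=\delta_{ij}$. Computing $D$ in the basis $\{\ell_j\}$ shows that
$$\Delta_S(x,y)=|\det(\ell_j(y_l))_{j\in S,\,l\le p}|.$$
Since $f_i=\sum_jf_i(x_j)\ell_j$, the Cauchy--Binet formula gives
$$|\det(f_i(y_l))|\le\sum_S|\det(f_i(x_j))_{i\le p,\,j\in S}|\,\Delta_S(x,y).$$
A term vanishes unless all points of $x_S$ lie outside $\Omega$, where $t\ge1$. By the first part of \eqref{G}, the determinant on the right is therefore at most $C^pq(x_S)$. Since $e^{ht/2}=q$ on $Y$, we get
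$$G(y)\le C^pq(y)\sum_Sq(x_S)\Delta_S(x,y),\qquad y\in Y^p.$$

On $\mathcal E$ we have $\sum_Sg(x_S)\le\mu(g)^p/p!\le C^p$. The first inequality in \eqref{q} now yields
$$\frac{G(y)}{g(y)}\le C^p\max_S\sqrt{q(x_S)q(y)}\,\Delta_S(x,y),\qquad y\in Y^p.$$
Raise this to the power $2\beta$ and bound the maximum by the sum. It remains to show that
$$J:=\int_{Y^p}(G/g)^{2\beta}\,dy\ge C^{-(1+\beta)p}p!.$$

If $\beta\le1$, then $g\le1$ and \eqref{G} give $(G/g)^{2\beta}\ge C^{-p}G^2$, and the claim follows. If $\beta>1$, then H\"older's inequality, $g\le1$ and \eqref{g} give
$$2^{-p}p!\le\int_{Y^p}(G/g)^2g^2\,dy\le J^{1/\beta}(CW)^{p(1-1/\beta)}.$$
Hence $J\ge2^{-\beta p}\,p!\,\bigl(p!/(CW)^p\bigr)^{\beta-1}\ge C^{-\beta p}p!$.
\end{proof}

\subsection{Proof of Lemma \ref{deficit}}\label{swap}
Let $I_S$ be the indicator of the condition $\sum_{j\notin S}g(x_j)\le C_1W$. It equals $1$ on $\mathcal E$, and it does not depend on $x_S$. Since $\Delta_S(x,y)^{2\beta}|D(x)|^{2\beta}=|D(x^{S,y})|^{2\beta}$, interchanging the integration variables $x_S$ and $y$ gives
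$$\E\left[I_S\int q(x_S)^\beta q(y)^\beta\Delta_S(x,y)^{2\beta}\,dy\right]
=\Bigl(\int q^\beta\,dV\Bigr)^p\,\E\bigl[I_S\,q(x_S)^\beta\bigr].$$
If $I_S=1$ for some $S$, then $\mu(g)\le C_1W+p$. Hence, for every configuration,
$$\sum_SI_S\,g(x_S)\le(C_1W+p)^p/p!\le C^p.$$
Now sum over $S$, and use Lemma \ref{gain}, the second inequality in \eqref{q}, and \eqref{g}. This gives
$$C^{-(1+\beta)p}\,p!\;\Prob(\mathcal E)\le e^{-\beta hp/2}(CW)^p.$$
Therefore $\Prob(\mathcal E)\le C^{(1+\beta)p}e^{-\beta hp/2}$, with $C$ independent of $C_0$. Since $\beta h\ge\varepsilon C_0^2\max(\beta,1)$, the right side is at most $e^{-\beta hp/4}$ when $C_0$ is large. \qed

\section{Overcrowding}\label{crowd}

In this section we prove Lemma \ref{rough}. Put $\lambda=\beta w^2$, so that $\lambda\ge1$.

\subsection{A single ball}

\begin{lem}\label{schwarz}
For every $M>0$ there is a constant $C_M$ with the following property. If $m\ge C_Mw^{2n}$ and $\Psi$ is an antisymmetric holomorphic section of $F^{\boxtimes m}$ over $X^m$, then for all $a\in X$,
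$$\int_{B(a,w)^m}|\Psi|^{2\beta}\le e^{-M\lambda m}\int_{B(a,8w)^m}|\Psi|^{2\beta}.$$
\end{lem}

\begin{proof}
Use Lemma \ref{std}(i) with $r=10w$, and let $U=\{|z|<2w\}$. Then $B(a,w)\subset U$ and $2U\subset B(a,8w)$. In the given frame, $\Psi$ is an antisymmetric holomorphic function $\psi$ on $(2U)^m$.

Each monomial in the Taylor series of $\psi$ involves $m$ distinct multi-indices in $\mathbb N^n$. At most $(j+1)^n$ multi-indices have degree at most $j$. Hence, for $m$ large, $\psi$ vanishes at the origin to an order $\nu\ge cm^{1+1/n}$.

For $z\in U^m$, the function $\zeta\mapsto|\psi(\zeta z)/\zeta^\nu|^{2\beta}$ is subharmonic near $\{|\zeta|\le2\}$. Compare its means on $|\zeta|=1$ and $|\zeta|=2$, and integrate in $z$. With respect to Lebesgue measure, this gives
$$\int_{U^m}|\psi|^{2\beta}\le2^{-2\beta\nu}\int_{(2U)^m}|\psi|^{2\beta}.$$
Restoring the weight and the volume form costs a factor of at most $C^me^{C\beta w^2m}\le e^{C\lambda m}$. Finally, $\beta\nu\ge cC_M^{1/n}\lambda m$, and the lemma follows when $C_M$ is large.
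\end{proof}

\subsection{Proof of Lemma \ref{rough}}
Take cells $Q_a$ of size $w$, and put
$$n_a=\mu(Q_a),\qquad g_a=\sup_{Q_a}g,\qquad B_a^*=B(a,8w).$$
By \eqref{t} and \eqref{g},
\begin{equation}\label{ga}
\sum_ag_a\le CWw^{-2n}.
\end{equation}
Call $a$ and $a'$ neighbours if $d(a,a')<9w$. There is a constant $\kappa$ such that each $a$ has at most $\kappa$ neighbours, and such that $g_a\le\kappa g_{a'}$ for neighbours. Put $\kappa'=2\kappa^3$, $M=3+\kappa'$ and $m_0=C_Mw^{2n}$.

We say that $a$ is a \emph{peak} if $n_a\ge m_0$ and $n_{a'}\le2\kappa^2n_a$ for all its neighbours $a'$. At a peak we have $\mu(B_a^*)\le\kappa'n_a$.

If $n_a\ge m_0$ and $a$ is not a peak, then $g_an_a\le g_{a'}n_{a'}/(2\kappa)$ for some neighbour $a'$. Such indices $a$ therefore contribute at most half of $\sum g_an_a$. Together with \eqref{ga}, this gives
\begin{equation}\label{peaks}
\mu(g)\le\sum_ag_an_a\le CW+2\sum_{a\text{ peak}}g_an_a.
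\end{equation}

Divide the indices into a bounded number of classes, in each of which the balls $B_a^*$ are disjoint. Fix a class $\mathcal C$, a subset $\mathcal I\subset\mathcal C$, and integers $m_a\ge m_0$ for $a\in\mathcal I$. We claim that
\begin{equation}\label{joint}
\Prob\bigl(a\text{ is a peak and }n_a=m_a,\text{ for all }a\in\mathcal I\bigr)\le\prod_{a\in\mathcal I}e^{-3\lambda m_a}.
\end{equation}

Let $\mathcal F$ be the event that $\mu(B_a^*)\le\kappa'm_a$ for all $a\in\mathcal I$. The probability in \eqref{joint} is at most
$$\sum_{(S_a)}\Prob\bigl(\mathcal F,\text{ and }x_{S_a}\in B(a,w)^{m_a}\text{ for all }a\in\mathcal I\bigr),$$
where the sum is over families of disjoint sets of labels with $|S_a|=m_a$. Moving particles within a ball $B_a^*$ does not affect $\mathcal F$. We may therefore apply Lemma \ref{schwarz} to each group $x_{S_a}$ in turn, with all other variables fixed. This replaces $B(a,w)$ by $B_a^*$ and produces the factor $\prod e^{-M\lambda m_a}$. On $\mathcal F$, at most $\prod2^{\kappa'm_a}$ families $(S_a)$ satisfy the resulting conditions. Since $\lambda\ge1$, the claim \eqref{joint} follows.

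Let $\Sigma$ be the sum of $g_an_a$ over the peaks in $\mathcal C$. Expand the product
$$e^{\lambda\Sigma}=\prod_{a\in\mathcal C}\bigl(1+\1_{\{a\text{ peak}\}}(e^{\lambda g_an_a}-1)\bigr).$$
As $g_a\le1$, we have $e^{\lambda g_am}-1\le g_ae^{\lambda m}$. Hence \eqref{joint} and \eqref{ga} give
$$\E e^{\lambda\Sigma}\le\prod_{a\in\mathcal C}\Bigl(1+g_a\sum_{m\ge1}e^{-2\lambda m}\Bigr)\le e^{CW}.$$
Thus $\Prob(\Sigma>C'W)\le e^{(C-C'\lambda)W}$. Take $C'$ large, sum over the classes, and use \eqref{peaks}. \qed

\section{The case of balls}\label{balls}

In this section we prove Theorem \ref{jlm}. Write $\mathcal S=R^{2n-1}$. We take $2R$ to be smaller than the injectivity radius, which is of order $\sqrt k$.

\subsection{The upper bound}
For $u\le R/2$, the $u$-neighbourhood of $\partial B$ has volume comparable to $u\mathcal S$. Apply Theorem \ref{main} with the width $u=w/C'$, where $C'$ is a sufficiently large constant.

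\subsection{The lower bound}
Let $l=Mw$, where the constant $M\ge1$ is chosen below. By the assumption $w\le cR$ we may arrange that $l\le R/4$. Put
$$\chi(x)=\eta\Bigl(\frac{d(a,x)-R}{l}\Bigr).$$
Here $\eta$ is a fixed smooth nonincreasing function, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$, with $\eta'=-1/2$ on $[-1/2,1/2]$. Then $|\nabla^j\chi|\le Cl^{-j}$ for $j=1,2$.

In this section $h=\varepsilon l^2$, and a subscript $s$ refers to the metric $|\cdot|^2e^{s\chi}$. We choose $\varepsilon$, independently of $M$, so that these metrics are $2\Lambda$-admissible for $|s|\le h$.

We first show that the tilt moves Bergman measure across $\partial B$. Both $\1_B$ and $\chi$ are nonincreasing functions of $d(a,\cdot)$. The integrand in the second formula \eqref{cov} for $\Cov_s(\1_B,\chi)$ is therefore nonnegative. By Lemma \ref{std}(iii), there is a constant $0<r_0<1$ such that $|K_s(x,y)|\ge c$ when $d(x,y)\le r_0$. The pairs with
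$$d(x,y)\le r_0,\qquad d(a,x)\le R-r_0/4,\qquad y\notin B$$
have measure at least $c\mathcal S$, and they satisfy $\chi(x)-\chi(y)\ge c/l$. Hence $\Cov_s(\1_B,\chi)\ge c\mathcal S/l$. By Lemma \ref{covlem}(ii), we can fix $M$ so that
\begin{equation}\label{shift}
\pm\bigl(\sigma_{\pm h}(B)-\sigma(B)\bigr)\ge c\varepsilon l\mathcal S\ge2w\mathcal S.
\end{equation}
In the other direction, Lemma \ref{covlem} gives
\begin{equation}\label{shift2}
|\sigma_{\pm h}(\chi)-\sigma(\chi)|\le Ch\int|\nabla\chi|^2\,dV\le Cl\mathcal S.
\end{equation}

For $s\in\{0,h,-h\}$, let $\Prob_s$ be the $\beta$-ensemble of the corresponding metric. Let $\mathcal G_s$ be the event that
$$|\mu(B(a,r))-\sigma_s(B(a,r))|\le w\mathcal S\qquad\text{for }r=R-l,\ R,\ R+l.$$
Theorem \ref{main}, with $2\Lambda$ in place of $\Lambda$ and with the width $w/C'$, shows that $\Prob_s(\mathcal G_s)\ge1/2$.

The function $\chi$ lies between the indicators of the smallest and the largest of these three balls, and the annulus between them has $\sigma_s$-measure at most $Cl\mathcal S$. Together with \eqref{shift2}, this gives
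$$|\mu(\chi)-\sigma(\chi)|\le Cl\mathcal S\qquad\text{on }\mathcal G_0\cup\mathcal G_h\cup\mathcal G_{-h}.$$

Now let $s=\pm h$. We have $d\Prob_s=Z_s^{-1}e^{\beta s(\mu(\chi)-\sigma(\chi))}\,d\Prob$, where $Z_s$ is a normalizing constant. Restricting the integral that defines $Z_s$ to $\mathcal G_0$, we find $Z_s\ge\frac12e^{-C\beta hl\mathcal S}$. Consequently
$$\Prob(\mathcal G_s)\ge Z_se^{-C\beta hl\mathcal S}\,\Prob_s(\mathcal G_s)\ge\tfrac14e^{-2C\beta hl\mathcal S}\ge e^{-C'\beta w^3\mathcal S}.$$
By \eqref{shift}, we have $\pm(\mu(B)-\sigma(B))\ge w\mathcal S$ on $\mathcal G_{\pm h}$. This finishes the proof. \qed

\section{Optimal matching}\label{matching}

\subsection{Proof of Theorem \ref{match}}
We begin with the lower bound. If $\Winf(\mu,\sigma)\le w$ and $w\le R\le c\sqrt k$, then $\mu(B(a,R))\le\sigma(B(a,R))+C_2wR^{2n-1}$. Apply Theorem \ref{jlm} with $2C_2w$ in place of $w$, and with $R$ a large constant multiple of $w$.

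For the upper bound, take cells of size $r=w/5$. There are at most $CN$ of them. Call two cells adjacent if their closures meet. The resulting graph is connected, and its degrees are bounded by a constant $\kappa$. Put $u=r/M$, where the large constant $M$ is chosen below.

Let $\Omega\ne\emptyset,X$ be a union of cells. Its \emph{outer cells} are those which are not in $\Omega$ but are adjacent to a cell of $\Omega$. Let $b\ge1$ be their number, and let $W(\Omega)$ be the volume of the $u$-neighbourhood of $\partial\Omega$. We claim that
\begin{equation}\label{layer}
cbu^{2n}\le W(\Omega)\le Cbur^{2n-1},
\end{equation}
with constants independent of $M$.

The closure of each outer cell contains a point of $\partial\Omega$, and the balls of radius $u$ about these points have bounded overlap. This gives the first inequality. For the second, a point within distance $u$ of $\partial\Omega$ lies in one of the sets
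$$\{x\in B(a,2r):|d(x,a)^2-d(x,a')^2|\le Cur\},$$
where $Q_a$ is an outer cell and $Q_{a'}$ is adjacent to it. Since $r\le c\sqrt k$, in normal coordinates at $a$ the gradient of $d(x,a)^2-d(x,a')^2$ differs by at most $r$ from a constant vector of length $2d(a,a')\ge2r$. Each of these sets therefore has volume at most $Cur^{2n-1}$. This proves \eqref{layer}.

By connectedness, $\Omega$ is determined by its outer cells and by which of the cells adjacent to them belong to $\Omega$. Hence at most $(2^\kappa CN)^b$ sets $\Omega$ have a given value of $b$. Apply Theorem \ref{main}, with width $u$, to each of them. We find that
\begin{equation}\label{all}
\mu(\Omega)\le\sigma(\Omega)+Cbur^{2n-1}\qquad\text{for all unions of cells }\Omega,
\end{equation}
except on an event of probability at most
$$\sum_{b\ge1}(2^\kappa CN)^be^{-c\beta u^{2n+2}b}\le e^{-c'\beta w^{2n+2}}.$$
The last inequality uses $w\ge Cw_*$, with $C$ large in terms of $M$.

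Each cell has $\sigma$-measure at least $cr^{2n}$. We fix $M$ so large that the error term in \eqref{all} is at most the $\sigma$-measure of the outer cells of $\Omega$. Given a finite set $E\subset X$, let $\Omega$ be the union of the cells that meet $E$. Then $\Omega$ and its outer cells lie in the $w$-neighbourhood $E_w$ of $E$, so \eqref{all} gives $\mu(E)\le\sigma(E_w)$. The measures $\mu$ and $\sigma$ have the same mass. By Hall's marriage theorem in its form for measures \cite{S}, they have a coupling supported in $\{d(x,y)\le w\}$. \qed

\subsection{Proof of Corollary \ref{fek}}
Keep $k$ fixed and let $\beta\to\infty$, so that $w_*=1$. By Theorem \ref{match}, there is a constant $C$ for which the open set
$$\mathcal O=\{x\in X^N:\Winf(\mu,\sigma)>C\}$$
has probability at most $e^{-c\beta}$. An open set containing a maximizer of $|D|$ has probability $e^{-o(\beta)}$. Hence $\mathcal O$ contains no Fekete configuration.

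Now let $\beta>0$ be arbitrary. Theorem \ref{match} and the triangle inequality give $\Winf(\mu,\sum\delta_{z_j})\le Cw_*$ with probability at least $1-1/N$. (If $w_*\ge c\sqrt k$, this follows from the bound on the diameter.) By Birkhoff's theorem, a coupling of two sums of $N$ unit masses contains the graph of a permutation in its support. \qed

\section*{Appendix: The proof of Lemma \ref{std}}

(i) Take a finite atlas of $X$. Make $\omega$ Euclidean at $a$ by a linear change of coordinates, and dilate by $\sqrt k$. This gives the coordinates $z$.

After a further rescaling by $r$, the form $r^{-2}i\partial\dbar\Phi$ is closed and has bounded coefficients on a Euclidean ball of radius $8$. The Poincar\'e lemma and the $L^2$ solution of the $\dbar$-equation on that ball give a real potential with bounded $L^2$ norm. Its Laplacian is bounded, so its $C^1$ norm is bounded on the ball of radius $4$. The weight of any holomorphic frame differs from $r^2$ times this potential by a pluriharmonic function, which is removed by a change of frame.

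(ii) For $k\ge k_0$, the curvature of $F\otimes K_X^{-1}$ is at least $k\omega/(2\Lambda)$. H\"ormander's estimate \cite[Chapter VIII]{D} then says that $\|v\|^2\le C\|\dbar v\|^2$ for every smooth section $v$ orthogonal to $H$.

To insert the weight we use the device of Berndtsson and Charpentier \cite{BC}. Put $v=f-Pf$. Then $ve^\theta$ is orthogonal to $H$ for the $2\Lambda$-admissible metric $|\cdot|^2e^{-\theta}$. Hence
$$\int|v|^2e^\theta\,dV\le C\int|\dbar f+v\,\dbar\theta|^2e^\theta\,dV.$$
When $|\nabla\theta|$ is small, the term containing $v$ can be absorbed in the left side.

(iii) The bound $\rho\le C$ follows from (i) and the sub-mean value inequality. It implies $|K|\le C$.

For the lower bound at a point $a$, fix a large constant $r$, and take the coordinates and the frame $e$ given by (i) on $B(a,10r)$. Let $\chi$ be a cut-off function at scale $r$, equal to $1$ for $|z|\le r$ and to $0$ for $|z|\ge2r$. Put $\gamma=n\chi\log(|z|^2/4r^2)$. Then $\gamma\le0$ and $i\partial\dbar\gamma\ge-Cr^{-2}k\omega$. If $r$ is large, H\"ormander's estimate with the singular weight $e^{-\gamma}$ gives a solution of $\dbar v=\dbar(\chi e)$ with $\int|v|^2e^{-\gamma}\,dV\le C$. This forces $v(a)=0$. The holomorphic section $f=\chi e-v$ satisfies $|f(a)|\ge c$ and $\|f\|\le C$, so $\rho(a)\ge c$.

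Finally, (i) and Cauchy's estimate show that $y\mapsto|K(x,y)|$ is Lipschitz with a uniform constant. Its value at $y=x$ is $\rho(x)\ge c$, which gives the last assertion. \qed

\end{document}
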